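\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fB}{\mathfrak B}
\newcommand{\one}{\mathbf 1}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tor}{\operatorname{Tor}}
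\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title[Moments of $L$--functions over Prime Polynomials]{Asymptotic Expansions for the Moments of $L$--functions over Prime Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11M38 (Primary), 11M32, 14F20, 16T05 (Secondary)}
\keywords{function fields, moments of quadratic Dirichlet $L$--functions, multiple Dirichlet series, prime polynomials, secondary terms}

\begin{abstract}
Let $P$ run over the monic irreducible polynomials of a given odd degree over a fixed finite field $\FF_q$ of odd order. For every $k$ we expand the $k$-th moment of $L(\frac12,\chi_P)$ in powers of $|P|$, with error $O(|P|^{1/2+\delta+\varepsilon})$, where $\delta=\log_q(2^{k+1}-1)$. For the first and second moments, studied by Andrade and Keating, the expansion consists of the main term alone, so the error is nearly of square--root size when $q$ is large. The third moment has a secondary term of size $|P|^{3/4}$, which we compute. The proof rests on the meromorphic continuation of a multiple Dirichlet series in which one variable carries the M\"obius function.
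\end{abstract}

\maketitle

\section{Introduction}

Mean values of quadratic Dirichlet $L$--functions become much harder to compute when the conductor is required to be prime. Over $\Q$, Jutila \cite{J} proved the formula for the first moment conjectured by Goldfeld and Viola \cite{GV}. Baluyot and Pratt \cite{BP} found the leading term of the second moment under the Generalized Riemann Hypothesis, and the recent preprint \cite{Pre} removes that hypothesis.

Over the rational function field $\FF_q(T)$ the corresponding sums are
\begin{equation}
M_k(g)=\sum_{\substack{P\ \mathrm{monic\ irreducible}\\ \deg P=2g+1}}(\log_q|P|)\,L(\tfrac12,\chi_P)^k,\qquad |P|=q^{2g+1}.
\end{equation}
For fixed $q\equiv1\pmod 4$, Andrade and Keating \cite{AK} proved that
\begin{equation}\label{eq:AK}
M_1(g)=|P|(g+1)+O(|P|^{3/4+\varepsilon}),\qquad M_2(g)=|P|\Big(\Big(1-\frac1q\Big)\frac{g^3}3+O(g^2)\Big).
\end{equation}
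Bui and Florea \cite{BF} obtained one more term,
\begin{equation}\label{eq:BF}
M_2(g)=|P|\Big(\Big(1-\frac1q\Big)\frac{g^3}3+\Big(\frac32+\frac1{2q}\Big)g^2+O(g^{3/2+\varepsilon})\Big),
\end{equation}
and a mixed second moment is treated by MacMillan \cite{Mac}. Andrade, Jung and Shamesaldeen \cite{AJS} used the recipe of \cite{CFKRS} to conjecture that $M_k(g)\sim|P|C_k(g)$, for an explicit polynomial $C_k$.

More is known for square--free conductors. There the work of Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and of Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} confirms the recipe, with a power saving, when $q$ is large in terms of $k$. Diaconu \cite{D} found a secondary term with exponent $\frac34$ in the third moment, and Diaconu and Twiss \cite{DT} conjectured terms with all the exponents $\frac12+\frac1{2j}$ in the higher moments. This suggests a question which goes beyond the recipe.

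\begin{problem}\label{prob}
Describe $M_k(g)$ up to an error $O(|P|^{1/2+\varepsilon})$.
\end{problem}

We answer it apart from a loss of $\log_q(2^{k+1}-1)$ in the exponent. The loss tends to zero as $q$ grows, and for $k\le3$ we compute every term.

We detect primes by the identity $\Lambda=\mu*\deg$, inside a multiple Dirichlet series of the kind defined by Diaconu and Pa\c sol \cite{DP}, Whitehead \cite{W} and Sawin \cite{S}. A theorem of Kapranov and Schechtman \cite{KS} relates such series to Nichols algebras, as explained by Sawin and Whitehead \cite{SW}. Braided vector spaces have also been applied to M\"obius sums by Ellenberg and Shusterman \cite{ES} and by Ma \cite{Ma}. Our main step is to adjoin divided powers to the Nichols algebra, on the model of Lusztig's quantum groups \cite{Lu}. This multiplies the series by an explicit product, and it makes the dual algebra a polynomial ring modulo $2$, which forces strong cancellation. Bounding twisted Betti numbers by reduction modulo a prime is a familiar device; see for instance \cite{PS}.

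\section{Statement of Results}

\subsection{Quadratic Dirichlet $L$--functions}

Let $q$ be any odd prime power. All polynomials in $T$ are monic, $P$ and $\pi$ denote irreducible ones, and $|f|=q^{\deg f}$. Implied constants may depend on $q$, $k$ and $\varepsilon$. For a character $\chi$ put
\[
\cL(u,\chi)=\sum_f\chi(f)|f|^{-1/2}u^{\deg f}.
\]
Thus $L(\frac12,\chi_P)=\cL(1,\chi_P)$, where $\chi_P(f)=(\frac Pf)$.

Call a polynomial $V$, possibly zero, \emph{symmetric of order $N$} if $V(u)=u^NV(1/u)$. Let $h$ be square--free and let $\chi$ be $(\frac h\cdot)$ or $(\frac\cdot h)$. If $\deg h$ is odd, then $\cL(u,\chi)$ is symmetric of order $\deg h-1$ and its zeros lie on $|u|=1$. If $\deg h$ is even, then $(1-\sqrt q\,u)\cL(u,\chi)$ is symmetric of order $\deg h$. For fixed $f$, the Prime Polynomial Theorem and Weil's bound give
\begin{equation}\label{eq:weil}
\sum_{\deg P=n}n\chi_P(f)=q^n1_{f=\square}+O_f(q^{n/2}).
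\end{equation}
For these facts see \cite{Ro}.

\subsection{The conjectured main term}

For $y=(y_1,\dots,y_k)$ let
\[
R_k(y)=\sum_{f_1\cdots f_k=\square}\frac{y_1^{\deg f_1}\cdots y_k^{\deg f_k}}{|f_1\cdots f_k|^{1/2}}.
\]
Its Euler product shows that $R_k(y)\prod_{i\le j}(1-y_iy_j)$ is holomorphic for $|y_i|<q^{1/4}$. With $\one=(1,\dots,1)$, the polynomial predicted by the recipe \cite{CFKRS,AJS} is
\begin{equation}\label{eq:Ck}
C_k(g)=\lim_{y\to\one}\ \sum_{\sigma\in\{\pm1\}^k}R_k(y_1^{\sigma_1},\dots,y_k^{\sigma_k})\prod_{i=1}^ky_i^{g(1-\sigma_i)}.
\end{equation}

\subsection{The main results}

In all three theorems $q$ is fixed and $g\to\infty$. Put
\[
B=2^{k+1}-1,\qquad\delta_k=\log_qB.
\]

\begin{thm}\label{thm:all}
Let $k\ge1$. For every $\varepsilon>0$,
\[
M_k(g)=\sum_{1\le j<1/(2\delta_k)}C_{k,j}(g)\,|P|^{\frac12+\frac1{2j}}+O\big(|P|^{\frac12+\delta_k+\varepsilon}\big).
\]
Here $C_{k,j}(g)$ is a polynomial in $g$ on each residue class modulo $j$, and $C_{k,1}=C_k$.
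\end{thm}

In particular the conjecture of \cite{AJS} holds when $q>B^2$. For $k\le2$ there are no terms with $j\ge2$.

\begin{thm}\label{thm:12}
For every $\varepsilon>0$,
\begin{align*}
M_1(g)&=|P|(g+1)+O\big(|P|^{\frac12+\log_q3+\varepsilon}\big),\\
M_2(g)&=|P|\left(\frac{(g+1)(g+2)(2g+3)}6-\frac{g(g-1)(2g-1)}{6q}\right)+O\big(|P|^{\frac12+\log_q7+\varepsilon}\big).
\end{align*}
\end{thm}

The first formula improves \eqref{eq:AK} for $q>81$, and the second improves \eqref{eq:BF} for $q>49$.

For the third moment define
\[
p(t)=(1-t)^4(1+4t+10t^2+6t^3),\qquad c(\vartheta)=\frac{(1+\vartheta)(1+6\vartheta+\vartheta^2)}{(1-\vartheta)^7}\prod_\pi p(\vartheta^{\deg\pi}).
\]
Since $p(t)=1-14t^3+\cdots$, the product converges absolutely at $\vartheta=\pm q^{-1/2}$.

\begin{thm}\label{thm:3}
For every $\varepsilon>0$,
\[
M_3(g)=|P|\,C_3(g)-\frac{q^{3g/2}}{2q}\Big(c(q^{-1/2})+(-1)^gc(-q^{-1/2})\Big)+O\big(|P|^{\frac12+\log_q15+\varepsilon}\big).
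\]
\end{thm}

\begin{cor}
If $q>15^4$, then $|P|C_3(g)-M_3(g)\asymp|P|^{3/4}$ for large even $g$. So the exponent $\frac34$ is the best possible in the conjecture of \cite{AJS} for $k=3$.
\end{cor}

\begin{proof}
We have $1+4t+10t^2+6t^3=(1+2t)^2+6t^2(1+t)>0$ for $-1<t<1$. Hence both numbers $c(\pm q^{-1/2})$ are positive. Moreover $\log_q15<\frac14$.
\end{proof}

We have not been able to remove $\delta_k$, which comes from Betti numbers that we bound exponentially in $g$. So Problem \ref{prob} remains open as stated, and our theorems give nothing new when $q\le B^2$. For $k\ge4$ we do not evaluate the $C_{k,j}$ with $j\ge2$.

\section{A Multiple Dirichlet Series}

\subsection{Definition and first properties}

We use $\overline\Q_2$--sheaves and identify $\overline\Q_2$ with $\C$. The following facts from \cite[\S\S4.1, 5.1--5.4]{BBD} are used freely. Direct images under finite maps and affine open immersions preserve perversity and do not lower weights. Finite direct images and intermediate extensions preserve purity. A mixed perverse sheaf has a weight filtration, and a pure one is geometrically semisimple. For a perverse sheaf of weight $0$ on an affine variety, $H^j_c$ has weights at most $j$ and vanishes for $j<0$.

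Let $I=\{a,b,1,\dots,k\}$, and let $e_i$ be the standard basis of $\Z^I$. For $d\in\N^I$, where $0\in\N$, put
\[
n(d)=d_a+d_b,\qquad m(d)=d_1+\dots+d_k,\qquad|d|=n(d)+m(d),\qquad x^d=x_a^{d_a}x_b^{d_b}y_1^{d_1}\cdots y_k^{d_k}.
\]
Let $X_d\cong\Aff^{|d|}$ be the space of tuples $f=(f_i)_{i\in I}$ with $\deg f_i=d_i$. For a polynomial $h$ write $h^d=(h^{d_i})_i$. We call $T^d$ the \emph{origin}, and the curve of all $(T-\theta)^d$ the \emph{diagonal}. Let $X_d'$ be the open set where the $f_i$ are pairwise coprime, and $\iota:X_d^\circ\to X_d$ the open set where their product is square--free.

Let $\cK_d$ be the quadratic Kummer sheaf on $X_d^\circ$ of the function
\[
\Phi=\disc(f_a)\Res(f_1\cdots f_k,\,f_af_b),
\]
shifted by $[|d|]$ and twisted by $(|d|/2)$. It is perverse, self--dual and pure of weight $0$. We need three perverse extensions of it,
\[
\cI_d=\iota_{!*}\cK_d\ \subset\ \cF_d\ \subset\ \cS_d=R\iota_*\cK_d,
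\]
where $\cF_d$ is the intermediate extension to $X_d$ of the restriction of $\cS_d$ to $X_d'$.

These sheaves are equivariant for translating the roots. They are also equivariant for scaling the roots by $\lambda^2$, with $\lambda\in\mathbb G_m$, which contracts $X_d$ to the origin. For any such equivariant $\cP$, the contraction principle \cite{Br} and Verdier duality give
\begin{equation}\label{eq:contract}
H^j_c(X_d,\cP)\cong\cH^{-j}(\DD\cP)_0^\vee .
\end{equation}
Here cohomology is geometric, and the subscript $0$ denotes the stalk at the origin.

For a family $\cP=(\cP_d)$, let $A_\cP(f)$ be $(-1)^{|d|-d_a}$ times the trace of Frobenius at $f\in X_d(\FF_q)$. Define the local and global series
\[
F_\cP=\sum_dA_\cP(T^d)\,x^d,\qquad Z_\cP=\sum_d\ \sum_{f\in X_d(\FF_q)}A_\cP(f)\,x^d.
\]
We omit $\cP$ when $\cP=\cI$. By Pellet's formula, on $X_d^\circ$ we have
\[
A(f)=q^{-|d|/2}\mu(f_a)\Big(\frac{f_af_b}{f_1\cdots f_k}\Big).
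\]

The same definitions apply over $\FF_Q$ for $Q=q^e$, and we regard the coefficients $F_d$ and $Z_d$ as functions of $Q$. They are \emph{power sums}, that is, functions $G(q^e)=\sum_\alpha n_\alpha\alpha^e$ with finitely many non--zero integers $n_\alpha$. These integers are determined by $G$. We call the $\alpha$ that occur the \emph{eigenvalues} of $G$, and $\sum|n_\alpha|$ its \emph{length}. Let $G^*$ be obtained by inverting the eigenvalues. On series, $*$ acts coefficientwise.

Let $\ell_d$ be the total dimension of the stalk of $\cI_d$ at the origin. Then $F_d$ has length at most $\ell_d$. By \eqref{eq:contract} and the trace formula,
\begin{equation}\label{eq:dual}
Z_d=F_d^*.
\end{equation}
The eigenvalues on $\cH^{-j}(\cI_d)_0$ have modulus at most $q^{-j/2}$. This space is zero for $j<\min(2,|d|)$, by the support condition along the diagonal. So
\begin{equation}\label{eq:dom}
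\text{the eigenvalues of $F_d$ have modulus at most $q^{-1}$ if $|d|\ge2$.}
\end{equation}
If a power sum $G$ obeys this bound, then $G^*$ and $QG$ have no common eigenvalue, and hence
\begin{equation}\label{eq:sep}
G^*=QG\quad\Longrightarrow\quad G=0.
\end{equation}

For $\cI$, the properties \eqref{eq:dual} and \eqref{eq:dom} and the next lemma are contained in \cite{S}.

\begin{lem}\label{lem:mult}
Let $\cP$ be $\cI$ or $\cF$. Then $F_{\cP,d}=0$ if $n(d)m(d)$ is odd. For $f=\prod_\pi\pi^{d_\pi}$, with $d_\pi\in\N^I$,
\begin{equation}\label{eq:mult}
A_\cP(f)=\prod_\pi F_{\cP,d_\pi}(|\pi|)\prod_{\pi\ne\pi'}\Big(\frac\pi{\pi'}\Big)^{n(d_\pi)m(d_{\pi'})}.
\end{equation}
\end{lem}

\begin{proof}
Scaling the roots by a non--square fixes the origin. It multiplies $\Phi$ by a non--square if $n(d)m(d)$ is odd, and then it changes the sign of $A_\cP$. This gives the first claim.

Let $\theta$ run over the distinct roots of $f$, with multiplicities $d_\theta\in\N^I$. The multiplication map $\prod_\theta X_{d_\theta}\to X_d$ is \'etale near $((T-\theta)^{d_\theta})_\theta$, and there it respects the open sets $X^\circ$ and $X'$. It pulls $\Phi$ back to the product of the functions $\Phi$ of the factors, times a unit $\Psi$. Direct images and intermediate extensions commute with \'etale base change, external products and lisse twists. So the stalk of $\cP_d[-|d|]$ at $f$ is the tensor product of the stalks of the $\cP_{d_\theta}[-|d_\theta|]$. Frobenius permutes the factors, and its action is twisted by the quadratic character of $\Psi$.

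The factors belonging to the roots of $\pi$ contribute $(-1)^{d_{\pi,a}}F_{\cP,d_\pi}(|\pi|)$ to the trace. We may suppose that $n(d_\pi)m(d_\pi)$ is even. Then pairs of roots of $\pi$ contribute to $\Psi$ a square times $\disc(\pi)^{d_{\pi,a}}$, whose character is $(-1)^{(\deg\pi-1)d_{\pi,a}}$. These signs multiply to $(-1)^{d_a}$, which cancels the sign in the definition of $A_\cP$. Pairs of roots of different primes contribute the residue symbols.
\end{proof}

Put $N_b(d)=m(d)$, and $N_i(d)=n(d)$ for $1\le i\le k$. The following functional equations are a case of those of Whitehead \cite{W} and of Sawin and Whitehead \cite{SW}. We give their argument in our normalization.

\begin{lem}\label{lem:fe}
Let $(G,\tau)$ be $(F,Q^{-1/2})$ or $(Z,Q^{1/2})$. Let $i\ne a$ and $d_i=0$. Let $V^G_d(u)$ be $\sum_{r\ge0}G_{d+re_i}u^r$, multiplied by $1-\tau u$ if $N_i(d)$ is even. Then $V_d^G$ is a polynomial, symmetric of order $2\lfloor N_i(d)/2\rfloor$.
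\end{lem}

\begin{proof}
Since $V^Z_d=(V^F_d)^*$, it is enough to treat $V_d=V^F_d$. If $|d|\le1$, then on $X_{d+re_i}$ the function $\Phi$ is constant or cuts out a smooth hypersurface through the origin. Accordingly $\cI$ is constant or vanishes at the origin, and $V_d$ is a constant.

Let $|d|\ge2$, and use induction on $|d|$ for all $Q$ at once. Fix $f'=\prod\pi^{d_\pi}\in X_d(\FF_Q)$. Let $h=f'_1\cdots f'_k$ if $i=b$, and $h=f'_af'_b$ otherwise. Write $h=h_0h_1^2$ with $h_0$ square--free, and let $\chi$ be $(\frac\cdot{h_0})$ or $(\frac{h_0}\cdot)$ in the two cases. By \eqref{eq:mult},
\begin{equation}\label{eq:slice}
\sum_{f_i}A(f',f_i)\,u^{\deg f_i}=\pm\cL(u,\chi)\prod_\pi V_{d_\pi}(\pm u^{\deg\pi};|\pi|).
\end{equation}
Multiply by $1-\sqrt Q\,u$ if $\deg h=N_i(d)$ is even. If $f'$ is off the diagonal, the product over $\pi$ is symmetric of order $2\deg h_1$ by induction. The whole expression is then symmetric of the required order. Each of the $Q$ points of the diagonal contributes $V_d(u)$. Summing over $f'$, we find that $V_d^*-QV_d$ is symmetric of the required order. Now apply \eqref{eq:sep} to those coefficients, and differences of coefficients, of $V_d$ that are claimed to vanish.
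\end{proof}

The next lemma takes the place of the identity $\sum_{h\mid f}\mu(h)=0$.

\begin{lem}\label{lem:cancel}
On $x_a=x_b$, the series $F$ and $Z$ depend only on $y$.
\end{lem}

\begin{proof}
Fix $n\ge1$ and $d_1,\dots,d_k$, and let $G=\sum_{d_a+d_b=n}F_d$. We show that $G=0$ by induction on $|d|$. This is clear for $|d|=1$. Otherwise compute $G^*=\sum_{d_a+d_b=n}Z_d$ by fixing the tuple $(f_af_b,f_1,\dots,f_k)$. The symbols in \eqref{eq:mult} depend only on this tuple, so the sum over the factorizations of $f_af_b$ is a product over primes. Off the diagonal, the factor at any $\pi\mid f_af_b$ is zero by induction. Hence $G^*=QG$, and \eqref{eq:sep} applies.
\end{proof}

\subsection{Secondary Lemmas}

Put $\epsilon_{ij}=-1$ if $i=j\ne a$, or if $i\in\{a,b\}$ and $j\in\{1,\dots,k\}$. Put $\epsilon_{ij}=1$ otherwise. The \emph{shuffle algebra} $\Sh_\Z$ is the free $\Z$--module on the words in the alphabet $I$, graded by $\N^I$. The product of two words is the sum of their shuffles, with a factor $\epsilon_{ij}$ whenever a letter $j$ of the second word is placed before a letter $i$ of the first. The coproduct cuts a word in two in all possible ways. This is a bialgebra for the braiding defined by the $\epsilon_{ij}$. Modulo $2$ it is an ordinary commutative Hopf algebra.

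Let $\Sh=\Sh_\Z\otimes\Q$. The \emph{Nichols algebra} $\fB\subset\Sh$ is the subalgebra generated by the letters. Let $U\subset\Sh$ be the subalgebra generated by the words $i^{(r)}$ that consist of one letter repeated $r$ times. Both are sub--bialgebras, since the coproduct of $i^{(r)}$ is $\sum_si^{(s)}\otimes i^{(r-s)}$. Let $U^\vee$ be the graded dual of $U$. Write $\Tor^K_{j,d}$ for the part of degree $d$ of $\Tor_j^K(\Q,\Q)$, and put
\[
\Omega=\{|x_a|,|x_b|<1/B,\ |y_1|,\dots,|y_k|<1\}.
\]

\begin{lem}\label{lem:alg}
\textup{(i)} The series $\sum_{j,d}\dim\Tor^{\fB}_{j,d}\,x^d$ converges on $\Omega$.

\textup{(ii)} For every $\varepsilon>0$ there is a $c_\varepsilon$ such that $\Tor^{U^\vee}_{j,d}=0$ for $j>\varepsilon|d|+c_\varepsilon$.
\end{lem}

\begin{proof}
Suppose that a connected graded ring is free of finite rank over $\Z$ in each degree. The bar complex shows that its Tor groups over $\Q$ have dimension at most that of its Tor groups modulo $2$. We also use Borel's theorem \cite[Theorem 7.11]{MM}: a connected graded commutative Hopf algebra of finite type over $\FF_2$ is a tensor product of algebras $\FF_2[\xi]$ and $\FF_2[\xi]/(\xi^{2^r})$. In the two cases below any minimal homogeneous set of generators will serve, so we take them homogeneous for $\N^I$.

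(i) The lattice $\fB\cap\Sh_\Z$ is a direct summand of $\Sh_\Z$. So its reduction is a Hopf subalgebra of $\Sh_\Z/2$. There every element of positive degree has square zero, because the shuffles of a word with itself come in equal pairs. Hence the reduction is $\bigotimes_\xi\FF_2[\xi]/(\xi^2)$. Its Hilbert series $h(x)=\prod_\xi(1+x^{\deg\xi})$ is that of $\fB$, and its Tor groups have total series
\[
\prod_\xi(1-x^{\deg\xi})^{-1}=\prod_{r\ge0}h(x^{2^r}).
\]
So it suffices to show that $h$ converges on $\Omega$.

In $\fB$ the letters $a,b$ commute, the letters $1,\dots,k$ commute, and all letters except $a$ have square zero. Thus $\fB$ is a quotient of the free product of two algebras with Hilbert series $h_1=(1+x_b)/(1-x_a)$ and $h_2=\prod_i(1+y_i)$. The free product has series $h_1h_2/(1-(h_1-1)(h_2-1))$. At positive points of $\Omega$ we have $h_1-1<2/(B-1)=1/(2^k-1)$ and $h_2-1<2^k-1$, so this series converges.

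(ii) Let $U_\Z$ be the subring of $\Sh_\Z$ generated by the $i^{(r)}$. It is a lattice in $U$ and is closed under the coproduct. The Hopf algebra $K=U_\Z/2U_\Z$ is cocommutative, since its generators are. So $K^\vee$ is commutative. For any letters $i_1,\dots,i_s$, the series
\[
\Big(\sum_ri_1^{(r)}t_1^r\Big)\cdots\Big(\sum_ri_s^{(r)}t_s^r\Big)
\]
is group--like. Pairing with it is therefore a ring homomorphism $K^\vee\to\FF_2[t_1,\dots,t_s]$. The coefficients of all these series span $K$, so the homomorphisms have no common kernel. Hence $K^\vee$ is reduced, and by Borel's theorem it is a polynomial ring.

Its $\Tor_j$ is spanned by exterior products of $j$ distinct generators. Let $c_\varepsilon$ be the number of generators of total degree less than $1/\varepsilon$. A product of degree $d$ has at most $\varepsilon|d|$ other factors.
\end{proof}

\begin{lem}\label{lem:compare}
The stalks of $\cI_d$ and $\DD\cF_d$ at the origin have the same dimensions, degree by degree, over $\overline\FF_q$ as over $\C$.
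\end{lem}

\begin{proof}
The space $X_d$ is the quotient by $\prod_iS_{d_i}$ of the space $\Aff^{|d|}$ of ordered roots. Finite direct images commute with extension by zero and with intermediate extension. So our stalks are the invariants in the stalks of the analogous sheaves on $\Aff^{|d|}$.

Stratify $\Aff^{|d|}$ over $S=\operatorname{Spec}\Z[\frac12]$ by the pattern of equal coordinates. The closure of a stratum $Y$ is an affine space. Blow up the intersections of its diagonals in order of increasing dimension, as in \cite{U}. The complement of $Y$ becomes a divisor with normal crossings relative to $S$. Each stratum of this divisor is, over the stratum to which it maps, the complement of a relative normal crossings divisor in a smooth proper scheme. Lisse sheaves are tame along all these divisors, because $S$ has generic characteristic zero. Hence the higher direct images in $\Aff^{|d|}$ of a lisse sheaf on $Y$ are lisse on every stratum and commute with base change on $S$ \cite[Th.\ finitude, Appendice]{SGA}.

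Our sheaves are built from the Kummer sheaf by extensions by zero, such direct images, and truncations along strata \cite[1.4.23, 2.1.11]{BBD}. So their stalks at the origin are the fibres of lisse sheaves on $S$, compatibly with the group action. The comparison of \'etale and singular cohomology finishes the proof.
\end{proof}

\subsection{Bounds for the cohomology}

We use the following case of the main results of Kapranov and Schechtman \cite[\S3.3]{KS}. Bialgebras are taken in $\Z^I$--graded complex vector spaces, braided by the $\epsilon_{ij}$.

\begin{thm}[Kapranov--Schechtman]\label{thm:KS}
There is an equivalence $\Loc$ between connected graded bialgebras and factorizable systems of perverse sheaves on the spaces $\operatorname{Sym}^N\C$. It takes graded duality to Verdier duality, and $\cH^{-j}(\Loc(K)_d)_0=\Tor^K_{j,d}$. The sheaves $\Loc(\Sh)$ and $\Loc(\fB)$ are the direct image and the intermediate extension, from the square--free locus, of the local system in degree $-N$ given by the braid group action on words of length $N$, twisted by the sign character.
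\end{thm}

Factorizable means that, on configurations lying in disjoint discs, the sheaf is the external product of the sheaves of the separate discs. Let $\pr:X_d\to\operatorname{Sym}^{|d|}\C$ be the finite map $f\mapsto\prod_if_i$. The part of degree $d$ of the local system in the theorem is the direct image of a rank one system on $X_d^\circ$. Its monodromy is $-\epsilon_{ii}$ around the discriminant of $f_i$, and $\epsilon_{ij}\epsilon_{ji}$ around the resultant of $f_i$ and $f_j$. These are the monodromies of $\sqrt\Phi$. Thus $\Loc(\Sh)_d=\pr_*\cS_d$ and $\Loc(\fB)_d=\pr_*\cI_d$.

\begin{prop}\label{prop:coh}
The series $\sum_d\ell_dx^d$ converges on $\Omega$, and $H^j_c(X_d,\cF_d)=0$ for $j>\varepsilon|d|+c_\varepsilon$.
\end{prop}

\begin{proof}
By \eqref{eq:contract}, Lemmas \ref{lem:alg} and \ref{lem:compare} and Theorem \ref{thm:KS}, it is enough to show over $\C$ that the map $\Loc(U)_d\to\pr_*\cS_d$ is an isomorphism onto $\pr_*\cF_d$. If $d$ involves only one index, this holds because $U$ and $\Sh$ agree in such degrees and $X'_d=X_d$.

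Otherwise use induction on $|d|$. The sheaves $\cF_d$ factorize, as in the proof of Lemma \ref{lem:mult}, so the claim holds off the diagonal. In degree $d$ the algebra $U$ has no indecomposable elements, by its definition. It has no primitive elements there either, since the primitive elements of $\Sh$ have length one. Thus $\Tor_{1,d}$ vanishes for both $U$ and $U^\vee$. It follows that $\Loc(U)_d$ has no quotient and no subobject supported on the diagonal. In particular our map is injective. The sheaf $\pr_*\cF_d$ also has no quotient supported on the diagonal, because the diagonal misses $X_d'$. Two subobjects of $\pr_*\cS_d$ with this property that agree off the diagonal are equal.
\end{proof}

\subsection{The meromorphic continuation}

\begin{prop}\label{prop:product}
There is a family of non--zero vectors $\gamma_\nu\in2\N^I$ with $a$--coordinate zero, finitely many of each size, such that for all $Q$
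\begin{equation}\label{eq:product}
Z_\cF=Z\prod_\nu(1-Qx^{\gamma_\nu}).
\end{equation}
The eigenvalues of Frobenius on $H^j_c(X_d,\cF_d)$ have modulus at most $q^j$.
\end{prop}

\begin{proof}
On the space of polynomials of degree $r$, let $\cM_r$ be the sign component of the direct image of the constant sheaf from the space of ordered roots, shifted by $[r]$. It is a pure intersection complex with trace function $\mu$. For $r\ge2$ its stalk at the origin and its compactly supported cohomology vanish. For $r=1$ the stalk lies in degree $-1$, with eigenvalue $1$, and the cohomology lies in degree $1$, with eigenvalue $q$.

Given a family $(\gamma_\nu)$, let $\cG_d$ be the sum, over all decompositions $d=d'+\sum r_\nu\gamma_\nu$, of the direct images of the external products of $\cI_{d'}$ and the $\cM_{r_\nu}$ under the finite maps
\[
(f',(h_\nu))\longmapsto f'\prod_\nu h_\nu^{\gamma_\nu}.
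\]
This is a geometrically semisimple perverse sheaf. Since the $\gamma_\nu$ are even, $\cG$ satisfies \eqref{eq:mult}, and
\[
F_\cG=F\prod_\nu(1-x^{\gamma_\nu}),\qquad Z_\cG=Z\prod_\nu(1-Qx^{\gamma_\nu}).
\]
We choose the family, by induction on $|d|$, so that $\cF_d$ and $\cG_d$ have the same composition factors over $\FF_q$. There is nothing to do for $|d|\le1$.

Let $|d|\ge2$, and form $\cG_d$ from the vectors of size less than $|d|$. By \eqref{eq:mult}, the trace functions of $\cF_d$ and $\cG_d$ agree off the diagonal over every $\FF_Q$. Trace functions determine composition factors \cite[Th\'eor\`eme 1.1.2]{La}, so the two sheaves have the same factors not supported on the diagonal. Each summand of $\cG_d$ is the finite direct image of an intersection complex on a space of dimension at least two, so $\cG_d$ has no other factors. The remaining factors of $\cF_d$ are translation equivariant. Their sum is therefore a constant sheaf $E[1]$ on the diagonal, where $E$ is a vector space with an action of Frobenius.

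We claim that all eigenvalues on $E$ equal $1$, and that $E=0$ unless $d\in2\N^I$ and $d_a=0$. Adding $\dim E$ copies of $d$ to the family then completes the induction.

Suppose first that $d$ involves only one index $i$, so that $\cF_d=\cS_d$. Keep only the variable $u$ with index $i$. By \eqref{eq:contract}, $F_\cF^*$ is the sum of $A(f)u^{\deg f}$ over square--free $f$. For $i=a$ this is $1-\sqrt Q\,u$, which equals $F^*$ because $\cI_{re_a}=\cM_r(r/2)$. For $i\ne a$ it is $(1-u^2)/(1-\sqrt Q\,u)=(1-u^2)F^*$. So $E$ is zero unless $d=2e_i$ with $i\ne a$, and then it is a line with eigenvalue $1$.

Now suppose that $d$ involves at least two indices. The sheaf $\cS_d$ has weights at least $0$. Its part of weight $0$ is geometrically semisimple and has no subobject supported outside $X_d^\circ$, so it equals $\cI_d$. Hence $E[1]$ has weights at least $1$, and the eigenvalues on $E$ have modulus at least $1$.

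The diagonal misses $X'_d$, so $\cH^{-1}(\cF_d)_0=0$. No composition factor has a stalk in degree $0$. In the spectral sequence of a composition series, every eigenvalue on $E$ must therefore cancel against an eigenvalue on $\cH^{-2}(\cG_d)_0$. The stalk of $\cG_d$ at the origin is the sum of the complexes $(\cI_{d'})_0[s]$, one for each way of writing $d-d'$ as a sum of $s$ distinct members of the family. For $d'\ne0$ their eigenvalues have modulus less than $1$. So only $d'=0$ and $s=2$ can serve. Then the eigenvalue is $1$, and $d$ is a sum of two earlier vectors. This proves the claim, and with it \eqref{eq:product}.

Finally, since $\cG_d$ is geometrically semisimple, the eigenvalues on $H^j_c(\cF_d)$ occur on $H^j_c(\cG_d)$. This is a sum of spaces $H_c^{j-s}(\cI_{d'})(-s)$ with $s\le j$. Their eigenvalues have modulus at most $q^{(j+s)/2}\le q^j$.
\end{proof}

\begin{prop}\label{prop:cont}
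For every $0<\eta<1$ there is a finite product $D$ of factors $1-qx^{2\beta}$, with $0\ne\beta\in\N^I$ and $\beta_a=0$, such that the power series $DZ$ converges on $\eta\Omega$.
\end{prop}

\begin{proof}
Write $\eta=q^{-\varepsilon}$, and let $D=\prod_{|\gamma_\nu|\le1/\varepsilon}(1-Qx^{\gamma_\nu})$. The coefficient of $x^d$ in $DZ$ is a power sum. Its length is at most the coefficient of $x^d$ in
\[
\prod_{|\gamma_\nu|\le1/\varepsilon}(1+x^{\gamma_\nu})\sum_{d'}\ell_{d'}x^{d'},
\]
and this series converges on $\Omega$. On the other hand
\[
DZ=Z_\cF\prod_{|\gamma_\nu|>1/\varepsilon}(1-Qx^{\gamma_\nu})^{-1}.
\]
By Propositions \ref{prop:coh} and \ref{prop:product}, the eigenvalues of the same power sum therefore have modulus at most $q^{\varepsilon|d|+c_\varepsilon}$. Take $Q=q$.
\end{proof}

\section{The $k$-th Moment}

\subsection{Preparation for the Proof}

From now on $Z$ is taken over $\FF_q$. Put
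\[
\Pi(u,y)=\sum_{\deg P\ \mathrm{odd}}\frac{\deg P}{|P|^{1/2}}\,u^{\deg P}\prod_{i=1}^k\cL(y_i,\chi_P).
\]
With $n=2g+1$, the coefficient of $u^n$ in $\Pi(u,\one)$ is $q^{-n/2}M_k(g)$. Let $Z_{\rm odd}$ be the part of $Z$ with $n(d)$ odd.

\begin{prop}\label{prop:primes}
The series
\begin{equation}\label{eq:diff}
u\,\frac{\partial Z_{\rm odd}}{\partial x_b}(u,u,y)-\Pi(u,y)
\end{equation}
converges for $|u|<1/B$ and $|y_i|<1$. If $D$ has the properties in Proposition \ref{prop:cont}, then $D(u,y)\Pi(u,y)$ converges for $|u|<\eta^{2k+1}/B$ and $|y_i|<1/\eta$.
\end{prop}

\begin{proof}
Fix $h=f_af_b$ and $f_1,\dots,f_k$. By \eqref{eq:mult} their contribution to $Z$ is a product over primes. By Lemma \ref{lem:cancel} the factor at each $\pi\mid h$ vanishes on $x_a=x_b$. So only $h=P^e$ contributes to the derivative, where $e$ and $r=\deg P$ are odd. After summing over the $f_i$, the contribution is
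\[
r\,u^{er}\prod_{i=1}^k\cL(y_i,\chi_P)\sum_{n(d)=e}d_b\,F_d(|P|)\,(y_1^{d_1}\cdots y_k^{d_k})^r.
\]
For $e=1$, Lemma \ref{lem:fe} shows that the last sum is $|P|^{-1/2}$. These terms give $\Pi$.

For $e\ge3$ we have $|F_d(|P|)|\le\ell_dq^{-r}$ by \eqref{eq:dom}. There are at most $q^r/r$ primes of degree $r$, and $|\cL(y_i,\chi_P)|\le2^r$. As $er\ge e+r-1$, these terms total at most
\[
\sum_{r\ge1}2^{kr}|u|^{r-1}\sum_dn(d)\,\ell_d\,|u|^{n(d)}|y_1|^{d_1}\cdots|y_k|^{d_k}.
\]
This is finite by Proposition \ref{prop:coh}, since $2^k\le B$.

The polynomial $D$ is even in $x_b$, and $Z_{\rm odd}(u,u,y)=0$. So $D$ times the first term of \eqref{eq:diff} is the corresponding derivative of $(DZ)_{\rm odd}$. Hence $D\Pi$ converges for $|u|<\eta/B$ and $|y_i|<\eta$. The coefficient of $u^n$ in $D\Pi$ has degree at most $n+O_D(1)$ in each $y_i$. So we may multiply the radii of the $y_i$ by $\eta^{-2}$ if we multiply that of $u$ by $\eta^{2k}$.
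\end{proof}

Let $\eta\to1$. We conclude that $\Pi(u,\one)$ is meromorphic for $|u|<1/B$, with poles only where $qu^{2j}=1$ for some $j\ge1$.

\subsection{The Main Term}

\begin{prop}\label{prop:main}
If $q>B^2$, the poles $u=\pm q^{-1/2}$ contribute $q^{n/2}C_k(g)$ to the coefficient of $u^n$ in $\Pi(u,\one)$.
\end{prop}

\begin{proof}
Fix $\rho$ with $q^{-1/2}<\rho<\min(1/B,q^{-1/4})$. By Proposition \ref{prop:primes}, $\Pi$ is meromorphic on a polydisc slightly larger than $|u|\le\rho$, $|y_i|\le1$. Its poles there lie on finitely many hypersurfaces $qy^{2m}=1$ and $\sqrt q\,uy^m=\pm1$, with $m\in\N^k$. Those of the first kind avoid $y=0$ and $y=\one$.

By \eqref{eq:weil}, every Taylor coefficient in $y$ of
\[
\Pi(u,y)-\frac{\sqrt q\,u}{1-qu^2}R_k(y)
\]
is holomorphic for $|u|<1$. So this difference has no pole along $u=\pm q^{-1/2}$ near $y=0$. These hyperplanes are irreducible, so they are not polar for the difference anywhere in the polydisc. For generic $y$ near $\one$, they therefore contribute $q^{n/2}R_k(y)$ to the coefficient of $u^n$ in $\Pi(u,y)$.

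For $y$ near $\one$, the symmetry of $\cL(y_i,\chi_P)$ gives
\[
\Pi(u,y)=y_i^{-1}\,\Pi(uy_i,y_1,\dots,y_i^{-1},\dots,y_k).
\]
This substitution replaces $m_i$ by $1-m_i$ in the hypersurface $\sqrt q\,uy^m=\pm1$. So only $m\in\{0,1\}^k$ can give poles near $y=\one$, and these are the images of the poles with $m=0$. Their total contribution is $q^{n/2}$ times the sum in \eqref{eq:Ck}. It is also the difference of two contour integrals, over a small circle and over $|u|=\rho$, and these are continuous in $y$. Let $y\to\one$.
\end{proof}

\subsection{Proof of the Theorem for the $k$-th Moment}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Write $q^{-n/2}M_k(g)$ by Cauchy's formula for $\Pi(u,\one)$. Move the contour to $|u|=q^{-\varepsilon}/B$, with $\varepsilon$ small. The new integral is $O(B^nq^{\varepsilon n})$. The poles crossed are of the form $\zeta q^{-1/(2j)}$, with $\zeta^{2j}=1$ and $1/(2j)>\delta_k$. Each contributes $\zeta^{-n}q^{n/(2j)}$ times a polynomial in $n$, and $\zeta^{-n}$ depends only on $g$ modulo $j$. Proposition \ref{prop:main} identifies the terms with $j=1$.
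\end{proof}

\section{The First and Second Moments}

\subsection{The poles for $k\le3$}

Let $k\le3$. Joining $b$ to each of $1,\dots,k$ gives the Dynkin diagram $A_2$, $A_3$ or $D_4$. Let $\Sigma\subset\N^I$ be its set of positive roots. It consists of $e_1,\dots,e_k$, the $2^k$ vectors $e_b+\sum_{i\in J}e_i$ with $J\subset\{1,\dots,k\}$, and, if $k=3$, the vector $2e_b+e_1+e_2+e_3$. Put
\[
D_\Sigma=\prod_{\beta\in\Sigma}(1-qx^{2\beta}).
\]
The first part of the next proof is the usual support argument for Weyl group multiple Dirichlet series; compare \cite[\S3]{DIPP}.

\begin{lem}\label{lem:finite}
For $(G,\tau)$ as in Lemma \ref{lem:fe}, the coefficient of each power of $x_a$ in $G\prod_{\beta\in\Sigma}(1-\tau^2x^{2\beta})$ is a polynomial. Every monomial $x^d$ in this series has $d_i\le N_i(d)+1$ for $i\ne a$. The series $D_\Sigma Z$ converges on $\Omega$.
\end{lem}

\begin{proof}
Let $i\ne a$. The reflection $d_i\mapsto N_i(d)-d_i$ permutes $\Sigma\setminus\{e_i\}$. So multiplication by the factors with $\beta\ne e_i$ preserves the symmetry in Lemma \ref{lem:fe} for the index $i$. Let $u$ be the variable with that index. On a line of exponents parallel to $e_i$, our series is then $1-\tau^2u^2$ times a symmetric polynomial of order $N_i-1$, or $1+\tau u$ times one of order $N_i$. In either case, unless it is zero, its lowest and highest exponents add up to $N_i+1$. This gives the second claim.

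Consider
\[
\Theta(d)=\sum_{i\ne a}(d_i^2-d_i)-n(d)m(d),\qquad\Theta_0(d)=\sum_{i\ne a}d_i^2-d_b\,m(d).
\]
For fixed $d_a$ the quadratic part of $\Theta$ is $\Theta_0$, which is positive definite as $k\le3$. As a function of $d_i$, $\Theta$ is convex and symmetric about $(N_i+1)/2$. If $x^d$ occurs and $2d_i>N_i(d)+1$, replace $d$ by the lowest exponent on its line. This lowers $|d|$ and does not lower $\Theta$. We end at a $d$ with $2d_i\le N_i(d)+1$ for all $i\ne a$, and there
\[
\Theta(d)+\Theta_0(d)=\sum_{i\ne a}d_i(2d_i-N_i(d)-1)\le0.
\]
So $\Theta\le0$ at every exponent that occurs. For fixed $d_a$ this leaves finitely many.

Write $D_\Sigma Z=\sum_rW_rx_a^r$, with polynomials $W_r$, and take $D$ from Proposition \ref{prop:cont}. Since $D$ does not involve $x_a$, the series $\sum_rDW_rx_a^r$ converges locally uniformly on $\eta\Omega$. So $\sum_rW_rx_a^r$ does the same off the hypersurface $D=0$, and then on all of $\eta\Omega$ by the maximum principle. Let $\eta\to1$.
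\end{proof}

So we may take $D=D_\Sigma$ in Proposition \ref{prop:primes}. For $k\le2$ the only possible poles of $\Pi(u,\one)$ in $|u|<1/B$ are $\pm q^{-1/2}$. For $k=3$ there can also be simple poles where $qu^4=1$.

\subsection{Proof of the Theorem for the First and Second Moments}

\begin{proof}[Proof of Theorem \ref{thm:12}]
By the last remark, only $j=1$ contributes in Theorem \ref{thm:all}. If $q\le B^2$, the stated main terms lie inside the error terms. It remains to compute \eqref{eq:Ck}. The Euler products give
\[
R_1(y)=\frac1{1-y^2},\qquad R_2(y)=\frac{1-y_1^2y_2^2/q}{(1-y_1^2)(1-y_1y_2)(1-y_2^2)}.
\]
Thus $C_1(g)=\lim_{y\to1}(1-y^{2g+2})/(1-y^2)=g+1$.

Let $\psi_g$ be the character of $\mathrm{Sp}(4)$ with highest weight $(g,g)$. For $k=2$ and $g\ge2$, Weyl's character formula shows that the sum in \eqref{eq:Ck} is $(y_1y_2)^g(\psi_g(y)-\psi_{g-2}(y)/q)$. Weyl's dimension formula gives $\psi_g(\one)=(g+1)(g+2)(2g+3)/6$.
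\end{proof}

\section{The Third Moment}

Let $k=3$. If $q\le15^4$, Theorem \ref{thm:3} is contained in Theorem \ref{thm:all}. So let $q>15^4$. We must find the residue of $\Pi(u,\one)$ at each $v$ with $qv^4=1$.

To treat the four poles together, we fix $v$ and from now on take $\sqrt q=v^{-2}$, which may be negative, and $|f|^{1/2}=v^{-2\deg f}$. A change in the sign of $\sqrt q$ only changes the signs of all the variables, so the preceding results remain valid. Scaling the roots of $P$ by a non--square shows that $\Pi(u,-y)=\Pi(u,y)$. Therefore
\begin{equation}\label{eq:Piv}
\Pi(u,\one)=\sum_{n=2g+1}M_3(g)\,v^{2n}u^n.
\end{equation}

\subsection{Preparation for the Proof}

Set $y_1=y_2=y_3=y$, and write the arguments of $G=F$ or $Z$ as $(x_a,x_b,y)$. By Lemma \ref{lem:mult} and \eqref{eq:dual} we have $G=G_{00}+G_{01}+G_{10}$, where the indices are the parities of $n(d)$ and $m(d)$. By Lemma \ref{lem:finite} these are power series in $x_a$ whose coefficients are rational functions. Put
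\[
z=(w,u,1),\qquad z'=(w,u^{-1},u),\qquad z''=(wu^3,u^2,u^{-1}),\qquad\kappa_\pm=\frac{1\mp\tau u}{1\mp\tau/u}.
\]
Lemma \ref{lem:fe}, applied first for $i=b$ and then for $i=1,2,3$, gives the following identities in $\C(u)[[w]]$:
\begin{equation}\label{eq:chain}
\begin{aligned}
(G_{00}\pm G_{10})(z')&=\kappa_\pm\,(G_{00}\pm G_{10})(z),&\qquad G_{01}(z')&=u\,G_{01}(z),\\
(G_{00}\pm G_{01})(z'')&=\kappa_\pm^3\,(G_{00}\pm G_{01})(z'),&G_{10}(z'')&=u^3\,G_{10}(z').
\end{aligned}
\end{equation}
As in \cite{D}, they carry the pole at $u=v$ to the pole at $x_b=1/\sqrt q$. Define
\[
E(x_a,y)=(1-\sqrt q\,x_b)Z\big|_{x_b=1/\sqrt q},\qquad E_Q(x_a,y)=(1-Q^{-1})(F_{00}+F_{10})(x_a,Q^{-1/2},y;Q).
\]
For $i=b$, the sum \eqref{eq:slice} has a pole only when $f_1f_2f_3$ is a square. All the signs in it are then $+$, and $\cL(u,\chi)=1/(1-\sqrt q\,u)$. Hence, as formal power series,
\begin{equation}\label{eq:euler}
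E(x_a,y)=\prod_\pi E_{|\pi|}(x_a^{\deg\pi},y^{\deg\pi}).
\end{equation}

At $x_a=0$ we use the known series of type $D_4$. Chinta and Gunnells \cite{CG} constructed a rational function $\phi(x_b,y_1,y_2,y_3;\tau)$, equal to $1$ at the origin, whose Taylor series has the four symmetries of Lemma \ref{lem:fe}. Its residue is given by \cite[Theorem A]{DIPP}, applied to the central node (see also \cite{D}):
\begin{equation}\label{eq:D4}
(1-\tau x_b)\phi\big|_{x_b=1/\tau}=(1-\tau^{-2}y_1^2y_2^2y_3^2)^{-1}\prod_{1\le i\le j\le3}(1-y_iy_j)^{-1}.
\end{equation}
We have $G=\phi$ at $x_a=0$. Indeed, a monomial $x^d$ of least degree in the difference would have $2d_i\le N_i(d)$ for all $i\ne a$. Then $\Theta_0(d)\le0$, so $d=0$, which is impossible. By the symmetry for $i=b$, $E_Q(0,y)$ is the value of \eqref{eq:D4} at $y_i=\tau y$, with $\tau=Q^{-1/2}$. Hence
\begin{equation}\label{eq:zero}
E(0,y)=(1-y^2)^{-6}(1-y^6/q)^{-1},\qquad E_Q(0,y)=(1-y^2/Q)^{-6}(1-y^6/Q^2)^{-1}.
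\end{equation}

\subsection{The Secondary Term}

\begin{prop}\label{prop:E}
The series $E(wv^3,v^{-1})$ in $w$ is well defined, and equals
\[
(1-v^{-2})^{-7}\,(1-w/v)\,Y(w).
\]
Here $Y$ is holomorphic for $|w|<|v|$ and continuous for $|w|\le|v|$, and $Y(v)=\prod_\pi p(v^{2\deg\pi})$.
\end{prop}

\begin{proof}
For a prime $\pi$ of degree $r$ put $s=v^r$ and $t=s^2=|\pi|^{-1/2}$. Divide each side of \eqref{eq:euler} by its value at $x_a=0$. Each power of $x_a$ then involves only finitely many primes, so we have an identity in $\C(y)[[x_a]]$.

We may put $y=1/v$ in it. Indeed, the local denominators from Lemma \ref{lem:finite} become $1-s^{4+4\beta_b-2m(\beta)}$, which are not zero. The global ones become $1-v^{-4+4\beta_b-2m(\beta)}$, and these vanish only for $\beta=e_b$, the pole that we have removed. By \eqref{eq:zero} we obtain
\begin{equation}\label{eq:Eprod}
E(wv^3,v^{-1})=(1-v^{-2})^{-7}\prod_\pi(1-t)^7(1-t^2)\,\lambda_\pi .
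\end{equation}
Here $\lambda_\pi$ is $(F_{00}+F_{10})(z'')$, taken with $Q=|\pi|$ and with $(w^r,s)$ in place of $(w,u)$.

For these values $\kappa_\pm=1\pm s+s^2$. So \eqref{eq:chain} gives
\begin{equation}\label{eq:lambda}
\lambda_\pi=(1+7t+13t^2+7t^3+t^4)F_{00}+t(3+7t+3t^2)F_{01}+s(1+7t+7t^2+t^3)F_{10},
\end{equation}
where the right side is evaluated at $(w^r,s,1)$. Let $|w|\le|v|$, and split the right side according to $n(d)$.

The terms with $n(d)=0$ have $F_{00}\pm F_{01}=(1\mp t)^{-3}$. They contribute
\[
\frac{1+4t+10t^2+6t^3}{(1-t)^3}=\frac{p(t)}{(1-t)^7}.
\]
The terms with $n(d)=1$ have $F_{10}=t(s-w^r)$. They contribute $t^2(1-(w/v)^r)(1+O(|t|))$.

Now fix $d_a,d_b$ with $n=d_a+d_b\ge2$. By Lemma \ref{lem:fe} the sum over $d_1,d_2,d_3$ is a polynomial of degree at most $n$ in each $y_i$, divided by $\prod_i(1-ty_i)$ if $n$ is even. By \eqref{eq:dom} its values at $y=\pm1$ are $O(|t|^2\sum_{d_1,d_2,d_3\le n}\ell_d)$. By Proposition \ref{prop:coh} this is $O(|t|^2(15+\varepsilon)^n)$. Since $|s|\le|v|<1/15$, all these terms together contribute $O(|t|^2|s|^2)=O(|t|^3)$.

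So the factor at $\pi$ in \eqref{eq:Eprod} is
\[
\big(1-|\pi|^{-1}(w/v)^r\big)\big(1+O(|\pi|^{-3/2})\big),
\]
uniformly for $|w|\le|v|$. The product of the first factors is $1-w/v$. The product $Y(w)$ of the second factors converges uniformly on the closed disc.

At $w=v$ we have $w^r=s$, and by Lemma \ref{lem:cancel} only the terms with $n(d)=0$ remain. The factor at $\pi$ is then exactly $(1-t^2)p(t)$. This gives the value of $Y(v)$.
\end{proof}

\subsection{Proof of the Theorem for the Third Moment}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Put $J(w,u)=(1-qu^4)Z_{10}(w,u,1)$. The monomials of $D_\Sigma Z$ have $d_i\le n(d)+1$ for $1\le i\le 3$. So, as in Proposition \ref{prop:primes}, this series converges at $y=1$ for $|w|,|u|<1/15$. Thus $J$ is holomorphic for $|w|<1/15$ and $u$ near $v$.

By Lemma \ref{lem:fe}, neither $Z_{01}$ nor $Z_{00}-Z_{10}$ has a pole along $x_b=1/\sqrt q$. So as $u\to v$, coefficientwise in $w$,
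\[
(1-qu^4)\,(Z_{00},Z_{01},Z_{10})(z'')\longrightarrow(E,0,E),\qquad E=E(wv^3,v^{-1}).
\]
For $\tau=v^{-2}$ and $u=v$ we have $\kappa_\pm^{-1}=v^{-2}(1\pm v+v^2)$. By the second line of \eqref{eq:chain}, the corresponding limits for $Z_{00}(z')$ and $Z_{10}(z')$ are $v^{-6}(1+v^2)(1+5v^2+v^4)E$ and $v^{-3}E$. The first line then gives
\begin{equation}\label{eq:J}
J(w,v)=v^{-7}(1+v^2)(1+6v^2+v^4)\,E(wv^3,v^{-1}).
\end{equation}

By Lemma \ref{lem:cancel} we have $J(u,u)=0$. Letting $w\to v$ radially in Proposition \ref{prop:E}, we deduce that
\[
v\frac{\partial J}{\partial u}(v,v)=-v\frac{\partial J}{\partial w}(v,v)=\lim_{w\to v}\frac{J(w,v)}{1-w/v}=-v^7c(v^2).
\]
Since $Z_{\rm odd}=Z_{10}$, Proposition \ref{prop:primes} shows that the polar part of $\Pi(u,\one)$ at $v$ is
\[
-\frac{v^7c(v^2)}{4(1-u/v)}.
\]
By \eqref{eq:Piv} its contribution to $M_3(g)$ is
\[
-\frac14v^{7-3n}c(v^2)=-\frac1{4q}(v^2)^{-3g}c(v^2).
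\]
Each of the values $v^2=\pm q^{-1/2}$ arises from two poles. By Lemma \ref{lem:finite} the only other poles in $|u|<1/15$ are $\pm q^{-1/2}$, and they give $|P|C_3(g)$. The proof of Theorem \ref{thm:all} now yields the formula.
\end{proof}

As a check on the constants, insert in \eqref{eq:lambda} the local series of the square--free family, namely $F_{00}\pm F_{01}=(1\mp t)^{-3}$ and $F_{10}=ts$. Then \eqref{eq:Eprod} and \eqref{eq:J} reproduce the secondary term found by Diaconu \cite{D} for odd degrees.

\end{document}
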